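\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath,a4wide}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{dfnz}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\step}[1]{\medskip\noindent\textbf{\textit{#1}}\ }

\begin{document}

\title{Well--posedness of the Willmore flow of planar networks\\ through singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent The classical Willmore flow of a planar network with prescribed angles stops when one of its curves shrinks to a point. We show that this does happen in finite time and that the flow nevertheless remains a well--posed problem. A collapsed curve transmits a force and a moment, and a complementarity condition decides when it opens again. For Triods and Theta--networks with angles of $120$ degrees, every initial network of finite energy has a unique global solution, which depends continuously on the data and converges to a stationary network. For general networks uniqueness and continuous dependence hold until a whole cycle shrinks to a point. The main point in the proof is a convexity inequality for the elastic energy whose constants do not depend on the lengths of the single curves. We also show that a curve can collapse and reopen any number of times, and that degenerate Theta--networks occur as limits for open sets of initial data.
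\end{abstract}

\section{Introduction}

A planar network is a finite family of curves whose ends are glued according to a given graph. The basic examples have three curves. In a Triod they join one triple junction to three fixed points, and in a Theta--network they join two triple junctions to each other. For $\mu>0$ the elastic energy of a network is
\[
E=\sum_i\int_{\gamma^i}\big((k^i)^2+\mu\big)\dd s\,,
\]
where $k^i$ is the curvature of the curve $\gamma^i$ and $s$ is arclength. Its $L^2$--gradient flow moves every curve with normal velocity
\begin{equation}\label{motion}
V=-2k_{ss}-k^3+\mu k\,,
\end{equation}
and the junctions move along. This flow was proposed by Barrett, Garcke and N\"urnberg~\cite{BGN}. Garcke, Menzel and Pluda~\cite{GMP1} proved short time existence and uniqueness for two versions of it: the $C^0$--flow, in which the angles at the junctions are free, and the $C^1$--flow, in which they stay equal to $120$ degrees. This paper is about the $C^1$--flow and, more generally, about the flow with any prescribed angles.

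\medskip

The energy does not bound the length of a single curve from below. A curve may collapse to a point, leaving a \emph{degenerate} network, and then the classical problem loses its meaning. We want to know whether this happens, and whether the initial network still determines the evolution afterwards.

We extend the flow to degenerate networks as follows. On a curve of positive length the force $N=2k_s\nu+(k^2-\mu)\tau$ and the moment $k$ are given by the geometry. A collapsed curve keeps its direction $\tau$, and it transmits the force $N$ and the moment $k$ that are needed to balance the junctions. The quantity $\sigma=N\cdot\tau+\mu-k^2$ is the rate at which the energy changes when the curve is opened. On a curve of length $\ell$ we require
\[
\ell\ge0\,,\qquad\sigma\ge0\,,\qquad\ell\sigma=0\,.
\]
Our main result is the following.

\begin{theorem*}
Consider Triods or Theta--networks with angles of $120$ degrees.
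\begin{enumerate}
\item[(i)] For every initial network of finite energy, degenerate or not, there is exactly one solution (in the sense of Definition~\ref{solution}), and it exists for all times. It depends continuously on the initial network and agrees with the classical $C^1$--flow as long as the latter exists.
\item[(ii)] As $t\to\infty$ the solution converges to a stationary network.
\item[(iii)] For every $n$ there is a nonempty open set of non--degenerate initial networks for which a curve collapses and reopens at least $n$ times. There is also a nonempty open set of Theta--networks whose flow is degenerate for all large times.
\end{enumerate}
For an arbitrary graph and arbitrary angles satisfying condition \textup{(H)} below, statement \textup{(i)} holds until the length of a cycle tends to zero. This is possible only for a cycle with zero total curvature, which has at least six edges if all angles are $120$ degrees.
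\end{theorem*}

The precise statements are Theorem~\ref{wellposed}, Corollary~\ref{cycles} and Theorems~\ref{convergence}, \ref{reopening} and~\ref{permanent}. We make no claim about the flow after the collapse of a cycle, nor about the $C^0$--flow. The graph never changes: a collapsed curve can reopen only between the two vertices that it joined before.

\medskip

The heart of the matter is uniqueness. The $L^2$--metric sees only normal displacements and gives almost no weight to a short curve, while the stiffness of such a curve is unbounded. We describe each curve by its length and its tangent angle, in which the energy is convex. The failure of convexity then comes only from the condition that the curves meet, and Lemma~\ref{identity} computes it exactly. Short curves form a forest, so their displacements, forces and moments can be read off from the long curves. This gives estimates that are uniform in the lengths (Lemmas~\ref{bounds} and~\ref{interpolation}). They lead to a Gronwall inequality for the normal distance of two solutions, from which we obtain both uniqueness and the a priori bounds.

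\medskip

For closed curves the flow is global by the work of Polden~\cite{Po} and of Dziuk, Kuwert and Sch\"atzle~\cite{DKS}; for convergence see~\cite{MP}. For the $C^0$--flow of networks, Garcke, Menzel and Pluda~\cite{GMP2} and Dall'Acqua, Lin and Pozzi~\cite{DLP} showed that the solution exists as long as no length and no junction degenerates. Benatti and Pluda~\cite[Theorem~7.1]{BP} recently proved a criterion of this kind in a general setting, in which only the lengths matter if the angles are prescribed. These results stop at the first collapse. The definition of a flow past singularities is named as an open problem in~\cite{GMP2}, and the long time behaviour with prescribed angles in~\cite[Section~6]{MPP}. Whether a degenerate Theta--network can be stationary is left open in~\cite{GMP1}. Theorem~\ref{permanent} gives immersed examples.

Degenerate networks were introduced for the minimization problem by Dall'Acqua, Novaga and Pluda~\cite{DNP} and by Del Nin, Pluda and Pozzetta~\cite{DPP}. Tangent angles are the unknowns in the second order flow of Novaga and Pozzi~\cite{NP}, and the description by forces and moments is classical for elastic rods. Our use of differences of solutions is modelled on the theory of convex gradient flows~\cite{Br} and on its extension by Degiovanni, Marino and Tosques~\cite{DMT}, which cannot be applied directly since our metric depends on the network and degenerates. Convergence is proved by Simon's method~\cite{Si}.

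\medskip

Section~2 defines the flow for degenerate networks. In Section~3 we prove that it is well posed. Section~4 treats convergence and the occurrence of singularities.

\section{The elastic flow for degenerate networks}

\subsection{Notation and definitions}

\subsubsection{Networks}

We fix $\mu>0$ and a finite connected graph with edges $i\in\{1,\dots,m\}$, each identified with $[0,1]$. An \emph{end} is a pair $(i,y)$ with $y\in\{0,1\}$, and $O(i,y)$ is the vertex at this end. Vertices of degree one are called \emph{endpoints}. They are pinned at pairwise distinct points of $\R^2$, and each of them is either \emph{Navier} or \emph{clamped}. All other vertices have degree at least three and are called \emph{junctions}. We put $\tau(\theta)=(\cos\theta,\sin\theta)$ and $\nu(\theta)=(-\sin\theta,\cos\theta)$. The angles are prescribed by a real number $\alpha^i_y$ for each end, and we assume:
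\begin{itemize}
\item[(H)] at each junction the vectors $\tau(\alpha^i_y)$ span $\R^2$, even after any one of them is removed.
\end{itemize}
At a triple junction this says that no two tangents are collinear.

\begin{dfnz}[Network]
A network is a triple $u=(p,\ell,\theta)$ of vertex positions $p_O\in\R^2$, lengths $\ell^i\ge0$ and angle functions $\theta^i\in H^1(0,1)$ such that
\begin{itemize}
\item the endpoints are at their prescribed positions, and each curve
\[
\gamma^i(x)=p_{O(i,0)}+\ell^i\int_0^x\tau(\theta^i)
\]
satisfies $\gamma^i(1)=p_{O(i,1)}$;
\item $\theta^i(y)-\alpha^i_y$ has a common value $\varphi_O$ for all ends at a junction $O$, and vanishes at clamped endpoints;
\item $(\theta^i)'=\ell^ik^i$ for some $k^i\in L^2(0,1)$.
\end{itemize}
The edge $i$ is \emph{collapsed} if $\ell^i=0$, in which case $\theta^i$ is constant. The network is \emph{regular} if no edge is collapsed.
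\end{dfnz}

Every $H^2$--network with the given angles has this form, for a choice of the $\alpha^i_y$ that records how its curves wind. Primes denote derivatives in $x$ and dots derivatives in time. We write $\tau,\nu$ for $\tau(\theta),\nu(\theta)$, we mostly omit the index $i$, and an integral without limits means $\sum_i\int_0^1\dd x$. The energy is
\[
E(u)=\int\ell\,(k^2+\mu)\,.
\]
The contribution of an edge is the supremum of $\int_0^1(2\hat k\theta'-\ell\hat k^2+\mu\ell)\dd x$ over $\hat k\in L^2(0,1)$. Hence it is convex and weakly lower semicontinuous in $(\ell,\theta)$.

Networks lie in the Hilbert space $X$ of all triples $(p,\ell,\theta)$ with $\theta^i\in H^1(0,1)$, whose norm we denote by $\|\cdot\|$. Let $\rho(u)$ be the least length of a cycle or of a path between two different endpoints. We set
\[
\M=\{u:\rho(u)>0\}\,,\qquad\M_\Lambda=\{u:E(u)\le\Lambda,\ \rho(u)\ge1/\Lambda\}\,,
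\]
and give $\M$ the distance $\|\tilde u-u\|+|E(\tilde u)-E(u)|$. Unless stated otherwise, the constants $C,c,c_0,h_0$ depend only on $\Lambda$ and the data fixed above.

\subsubsection{Short edges}\label{forest}

Let $0<h<\rho(u)/m$. We call an edge \emph{short} if $\ell^i<h$ and \emph{long} otherwise. Each connected component of the union of the short edges is a tree which contains at most one endpoint, and a long edge is attached to one of its junctions. We root the tree at its endpoint if it has one, and at any vertex otherwise. If a short edge is removed, the part of the tree that does not contain the root has only junctions as vertices. For small $h$ the short edges are exactly the collapsed ones.

An \emph{$h$--interval} is a subinterval of arclength $h$ of a long edge, or a whole short edge. If a function $\psi$ on an interval $I$ of length $h$ differs by at most $\varepsilon$ from an affine function with slope $\lambda$, then
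\begin{equation}\label{affine}
\sup_I|\psi|+h|\lambda|\le C\big(h^{-1/2}\|\psi\|_{L^2(I)}+\varepsilon\big)\,,
\end{equation}
by scaling and the equivalence of norms on affine functions.

\subsection{Definition of the flow}

The symbol $\sum_O\pm$ denotes the sum over the ends at $O$, with the sign $+$ for $y=1$ and $-$ for $y=0$.

\begin{dfnz}[Balance]\label{balance}
A network $u$ is \emph{balanced by the load} $f\in L^2((0,1);\R^2)^m$ if there are \emph{multipliers} $k^i\in H^1(0,1)$ and $N^i\in H^1((0,1);\R^2)$ such that
\begin{equation}\label{system}
\begin{cases}
\theta'=\ell k\,,\quad 2k'=\ell N\cdot\nu\,,\quad N'=-f&\text{on each edge,}\\
\sum_O\pm k^i(y)=0\,,\quad\sum_O\pm N^i(y)=0&\text{at each junction,}\\
k^i(y)=0&\text{at Navier endpoints,}\\
\sigma^i\ge0\,,\quad\ell^i\sigma^i=0&\text{for each edge,}
\end{cases}
\end{equation}
where $\sigma^i=\int_0^1\big(N^i\cdot\tau^i+\mu-(k^i)^2\big)\dd x$.
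\end{dfnz}

The first line of~\eqref{system} implies
\begin{equation}\label{tangential}
(N\cdot\tau-k^2)'=-f\cdot\tau\,.
\end{equation}

\begin{dfnz}[Admissible network]
A network $u\in\M$ is \emph{admissible} if it is balanced by a load of the form $f=\ell V\nu$ with $V\in L^2$. Its \emph{slope} is $v=(\int\ell V^2)^{1/2}$, and it is \emph{stationary} if $v=0$.
\end{dfnz}

\begin{rem}\label{unique}
Let $u$ be admissible. By~\eqref{tangential} the integrand of $\sigma^i$ is constant. If $\ell^i>0$, the curve is therefore of class $H^4$, $N=2k_s\nu+(k^2-\mu)\tau$, and $V$ is given by~\eqref{motion}. On a collapsed edge $k$ and $N$ are constant, and they are determined by the junction conditions through the trees of Section~\ref{forest}. Thus $u$ determines its multipliers and its slope. This argument does not use the sign of $\sigma^i$.

For regular networks the junction conditions in~\eqref{system} are the natural boundary conditions of the $C^1$--flow.\footnote{In~\cite[Section~4]{GMP1} the term $k^2\tau$ is printed with the opposite sign. We use the sign given by the first variation formula of that paper. The term is of lower order and does not affect the short time existence proof.}
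\end{rem}

\begin{dfnz}[Solution]\label{solution}
A solution on $[0,T)$ is a continuous map $u:[0,T)\to\M$ with $u\in H^1_{\mathrm{loc}}((0,T);X)$ such that, for almost every $t$, the network $u(t)$ is admissible and
\[
\dot\gamma^i\cdot\nu^i=V^i\qquad\text{on every edge with }\ell^i(t)>0\,.
\]
\end{dfnz}

\section{Well--posedness}

\subsection{Estimates at a fixed time}

Let $u$ be a network with a given bounded function $k$ such that $\theta'=\ell k$. If $u$ is balanced, $k$ is its multiplier. For a second network $\tilde u$ we write $\delta\gamma=\tilde\gamma-\gamma$, and similarly for the other quantities. We define
\begin{gather*}
d^2=\int\ell\,(\delta\gamma\cdot\nu)^2\,,\qquad Q=\int\tilde\ell\,(\tilde k-k)^2\,,\qquad R=\delta\ell\,\delta\theta\,\nu+\tilde\ell\,(\tilde\tau-\tau-\delta\theta\,\nu)\,,\\
Z=\max_i\big(|\delta\ell^i|+\|\delta\gamma^i\|_\infty\big)\,,\qquad Y=\max_i\|\delta\theta^i\|_\infty\,,
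\end{gather*}
and $\tilde d^2=\int\tilde\ell\,(\delta\gamma\cdot\tilde\nu)^2$. Note that $|R|\le|\delta\ell||\delta\theta|+\tilde\ell\,\delta\theta^2$ and
\begin{equation}\label{differences}
\delta\theta'=\tilde\ell\,(\tilde k-k)+\delta\ell\,k\,,\qquad\delta\gamma'=\delta\ell\,\tau+\ell\,\delta\theta\,\nu+R\,.
\end{equation}

\begin{lemma}\label{identity}
If $u$ is balanced by $f$, then for every network $\tilde u$
\[
E(\tilde u)-E(u)+\int f\cdot\delta\gamma=Q+\sum_i\sigma^i\tilde\ell^i+\int N\cdot R\,.
\]
\end{lemma}
\begin{proof}
Expanding the square in $Q$ gives $E(\tilde u)-E(u)=Q+\int2k\,\delta\theta'+\int(\mu-k^2)\delta\ell$. We integrate the second term by parts. The boundary terms cancel, since $\delta\theta$ has a common value at each junction and $k\,\delta\theta=0$ at the endpoints. By~\eqref{system} and~\eqref{differences},
\[
E(\tilde u)-E(u)=Q+\sum_i\sigma^i\tilde\ell^i-\int N\cdot(\ell\,\delta\theta\,\nu+\delta\ell\,\tau)=Q+\sum_i\sigma^i\tilde\ell^i+\int N\cdot R-\int N\cdot\delta\gamma'\,.
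\]
Finally $\int N\cdot\delta\gamma'=\int f\cdot\delta\gamma$, where again the boundary terms cancel.
\end{proof}

\begin{lemma}\label{bounds}
If $u\in\M_\Lambda$ is balanced by $f$, then $\|N\|_\infty+\|k\|_\infty\le C(1+\int|f|)$. If $u$ is admissible, then
\[
\|N\|_\infty\le C(1+v)^{3/4}\,,\qquad\|k\|_\infty\le C(1+v)^{1/4}\,.
\]
\end{lemma}
\begin{proof}
Let $h\le h_0$ with $h_0$ small. Let $F$ be the supremum of $\int_I|f|\dd x$ over all $h$--intervals $I$, and let $S=\int|f\cdot\tau|$. On an $h$--interval $I$ of a long edge, $\theta$ oscillates by at most $\sqrt{h\Lambda}$. Hence $2k_s=N\cdot\nu$ oscillates by at most $F+\sqrt{h\Lambda}\,\|N\|_\infty$, and~\eqref{affine} gives
\[
|k|+h|N\cdot\nu|\le C\big(h^{-1/2}+hF+h^{3/2}\|N\|_\infty\big)\quad\text{on }I\,.
\]
Moreover $k^2\le\Lambda/h+\int_I|2kk_s|\dd s\le\Lambda/h+\sqrt{h\Lambda}\,\|N\|_\infty$. Since $\sigma^i=0$, \eqref{tangential} gives $|N\cdot\tau|\le k^2+\mu+S$. So on long edges
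\[
|N|\le C\big(h^{-3/2}+F+S+h^{1/2}\|N\|_\infty\big)\,.
\]
Along a short edge $N$ changes by at most $F$, and $k$ by at most $h\|N\|_\infty$. Remove a short edge and add the junction conditions over the part of its tree that does not contain the root. This expresses $N$ and $k$ on the removed edge by their values on long edges, up to errors $CF$ and $Ch\|N\|_\infty$. After absorbing $h^{1/2}\|N\|_\infty$ we obtain, on all edges,
\[
|N|+h^{-1}|k|\le C\big(h^{-3/2}+F+S\big)\,.
\]
The first claim follows with $h=h_0$. If $u$ is admissible, then $S=0$ and $F\le v\sqrt h$, and we take $h=h_0(1+v)^{-1/2}$.
\end{proof}

The next lemma shows that the normal distance $d$ and the convexity term $Q$ control all other differences, including those on collapsed edges.

\begin{lemma}\label{interpolation}
There are $c_0,h_0>0$ with the following property. Let $u\in\M_\Lambda$ and $E(\tilde u)\le\Lambda$, and assume that $u$ and $\tilde u$ are \emph{close}, by which we mean $Y+\int|\delta\theta'|\le c_0$. Let $0<h\le h_0$ with $h\|k\|^2_\infty\le1$, and put $G_h=\sqrt Q+h^{-2}d$. Then
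\[
Z+hY\le Ch^{3/2}G_h\,,\qquad\|\delta u\|\le CG_h\,,\qquad\int|R|\le Ch^{3/2}G_h^2\,.
\]
\end{lemma}
\begin{proof}
The constants $C$ below do not depend on $c_0,h_0\le1$. The components $w=\delta\gamma\cdot\nu$ and $z=\delta\gamma\cdot\tau$ satisfy
\begin{equation}\label{wz}
w'=\tilde\ell\sin\delta\theta-\ell kz\,,\qquad z'=\delta\ell-\tilde\ell\,(1-\cos\delta\theta)+\ell kw\,.
\end{equation}
Multiply the first equation by $\delta\theta$ and integrate by parts. Since $\int\ell|k|\le C$, we get
\begin{equation}\label{square}
\int\tilde\ell\,\delta\theta^2\le CZ\Big(Y+\int|\delta\theta'|\Big)\le Cc_0Z\,.
\end{equation}
Let $W=\max_O|\delta p_O|+\|w\|_\infty$. Integrating the second equation over $[0,1]$ and then over $[0,x]$ bounds first $|\delta\ell|$ and then $|z|$ by $C(W+c_0Z)$. Thus $Z\le CW$ if $c_0$ is small.

On an $h$--interval $I$ we have $\tilde\ell|I|\le h+Z$, where $|I|$ is the length in $x$. By~\eqref{differences}, the oscillation of $\delta\theta$ on $I$ is at most $\sqrt{(h+Z)Q}+h^{-1/2}Z$. Write $w'=\ell\sin\delta\theta+(\delta\ell\sin\delta\theta-\ell kz)$. The modulus of the bracket has integral at most $(c_0+\sqrt h)Z$ over $I$. Hence, for any $x_0\in I$, the function $w$ differs on $I$ from an affine function of arclength with slope $\sin\delta\theta(x_0)$ by at most
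\[
\varepsilon=h\sqrt{(h+Z)Q}+(c_0+2\sqrt h)Z\,.
\]
Put $K=h^{-1/2}d+\varepsilon$. By~\eqref{affine}, $|w|+h|\delta\theta|\le CK$ on the long edges.

The function $\delta\theta$ is continuous across junctions and oscillates by at most $\varepsilon/h$ on each short edge. As every tree of short edges meets a long edge, $hY\le CK$. Consequently $w$ oscillates by at most $CK$ on each short edge.

At a junction $O$ the values of $w$ are the components of $\delta p_O$ along the normals. By (H), $|\delta p_O|$ is bounded by a constant times the largest of these values, even if the end that leads to the root is left out. So if $|w|\le CK$ on all other edges at $O$, then $|\delta p_O|\le CK$, and hence $|w|\le CK$ also on the short edge that leads to the root. Induction from the leaves to the root of each tree gives $W\le CK$. Altogether
\[
Z+hY\le C\big(h^{-1/2}d+h^{3/2}\sqrt Q+h\sqrt{ZQ}+(c_0+\sqrt h)Z\big)\,.
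\]
For small $c_0$ and $h_0$, Young's inequality yields $Z+hY\le C(h^{3/2}G_h+h^2Q)$. Since $Q\le C(1+\|k\|_\infty^2)$, we have $hQ\le C$ and so $h^2Q\le Ch^{3/2}\sqrt Q$. This proves the first estimate. The second follows from it and~\eqref{differences}. For the third, \eqref{square} gives $\int|R|\le CZ\|\delta u\|$.
\end{proof}

Let $u\in\M_\Lambda$ be admissible, and let $\tilde u$ be close to $u$ with $E(\tilde u)\le\Lambda$. For $h=c(1+v)^{-1/2}$, Lemma~\ref{bounds} gives $h\|k\|_\infty^2\le Cc$ and $h^{3/2}\|N\|_\infty\le Cc^{3/2}$. With $c$ small, Lemmas~\ref{identity} and~\ref{interpolation} give the convexity inequality
\begin{equation}\label{convexity}
E(\tilde u)-E(u)+\int\ell V\,\delta\gamma\cdot\nu\ \ge\ \tfrac12Q-C(1+v)^2d^2\,.
\end{equation}
In particular $-V$ is a subgradient of $E$ for the normal $L^2$--metric, also at degenerate networks.

We need two more facts. We say that networks converge \emph{uniformly} if $p$ and $\ell$ converge and $\theta$ converges uniformly. A sequence in $\M_\Lambda$ with bounded $p$ and $\theta$ has a subsequence which converges uniformly to an element of $\M_\Lambda$.

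\begin{lemma}\label{closed}
Let $u_j\in\M_\Lambda$ converge uniformly to $u$. Suppose that $u_j$ is balanced by $\hat\ell_jV_j\hat\nu_j$, where $\hat\ell_j\to\ell$, $\hat\nu_j\to\nu$ uniformly and $\int\hat\ell_jV_j^2\le B^2$. Then $u$ is admissible with $v\le B$, and $u_j\to u$ in $\M$. The multipliers converge uniformly and the loads converge weakly in $L^2$.
\end{lemma}
\begin{proof}
By Lemma~\ref{bounds} and~\eqref{system}, the multipliers are bounded in $H^1$. Along a subsequence they converge uniformly, and $\hat\ell_j^{1/2}V_j$ converges weakly in $L^2$. We can pass to the limit in~\eqref{system}, and the limit load has the form $\ell V\nu$ with $\int\ell V^2\le B^2$. By Remark~\ref{unique} the whole sequence of multipliers converges. Since $\theta_j'=\ell_jk_j$, we get convergence in $X$ and of the energy.
\end{proof}

\begin{lemma}\label{density}
\begin{enumerate}
\item[(a)] The smooth regular admissible networks with $k=k_{ss}=0$ at all ends are dense in $\M$.
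\item[(b)] Let $u\in\M$ have exactly one collapsed edge $i_0$, and let $\sigma_0\in\R$. Then $u$ is a limit in $\M$ of smooth networks in which exactly this edge is collapsed, which have $\sigma^{i_0}=\sigma_0$, and which are admissible except possibly for the sign of $\sigma^{i_0}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the chord $\ell\int_0^1\tau(\theta)\dd x$ of an edge with $\ell>0$. Its derivative maps $\R\times C_c^\infty(0,1)$ onto $\R^2$. Indeed, a vector $N$ orthogonal to the range satisfies $N\cdot\nu\equiv0$ and $\int_0^1N\cdot\tau\dd x=0$, so $N=0$. By the inverse function theorem, a small error in the chord can be corrected by a small change of $(\ell,\theta)$ in a fixed two--dimensional subspace of $\R\times C_c^\infty(0,1)$.

Given $u\in\M$, we can thus replace all collapsed edges by straight segments of small length, move the junctions of their trees accordingly, and correct the chords of the other edges. Hence regular networks are dense, and in (a) we may assume that $u$ is regular.

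We prescribe $k=0$ at all ends, so that $N=2k_s\nu-\mu\tau$ at the ends of non--collapsed edges. In case (b) we put $k^{i_0}=0$ and $N^{i_0}=(\sigma_0-\mu)\tau^{i_0}$. By (H) there are values $\lambda^i_y$ of $k_s$ at the ends of the non--collapsed edges for which $\sum_O\pm N=0$ at each junction. On such an edge, approximate $\theta$ in $H^1$ by smooth functions $\theta_j$ which equal $\theta(y)$ near $y\in\{0,1\}$. Take smooth $\zeta_j\to0$ in $H^1$ which equal $\frac12\lambda^i_y(x-y)^2$ near $y$. For $\hat\ell$ near $\ell$, the curve with length $\hat\ell$ and angle function $\theta_j+\hat\ell^{\,2}\zeta_j$ has $k=k_{ss}=0$ and $k_s=\lambda^i_y$ at its ends. Its chord converges to the original one in $C^1$ as a function of the correction parameters, so it can be corrected as above.
\end{proof}

The networks in (a) have $V=0$ at all ends. Hence they also satisfy the fourth order compatibility conditions of~\cite{GMP1}.

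\subsection{Short time existence}

\begin{prop}\label{shorttime}
Let $u_0\in\M_\Lambda$ be admissible with slope $v_0$, and let $B^2\ge v_0^2+1$. There is $T=T(\Lambda,B)>0$ and a solution $u\in H^1((0,T);X)$ with $u(0)=u_0$, such that each $u(t)$ is admissible with slope at most $B$.
\end{prop}
\begin{proof}
In this proof constants may also depend on $B$. We construct networks $u_j$ by an implicit Euler scheme with a small time step $\eta$, starting from $u_{-1}=u_0$. Let $Z_j,Y_j,Q_j,d_j$ be the quantities of the pair $(u_{j-1},u_j)$, and let $g_j=(\sqrt{Q_j}+d_j)/\eta$, so that $g_0=0$. Assume that $u_j\in\M_{2\Lambda}$ is balanced by a load $f_j=\ell_{j-1}V_j\nu_{j-1}$, and that
\begin{equation}\label{induction}
v_j^2:=\int\ell_{j-1}V_j^2\le B^2\,,\qquad Z_j+Y_j\le\sqrt\eta\,.
\end{equation}

\step{Step 1: The minimization problem.}
Let $\tilde u$ be close to $u_j$ with $E(\tilde u)\le E(u_j)$. Let $Z,Y,Q,d$ refer to the pair $(u_j,\tilde u)$, and put $G=\sqrt Q+d$. The multipliers of $u_j$ are bounded by Lemma~\ref{bounds}. Lemma~\ref{interpolation}, with $h=c\sqrt{d/G}$ (or $h\to0$ if $d=0$) and with $h=c$, gives
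\begin{equation}\label{multiplicative}
Z\le Cd^{3/4}G^{1/4}\,,\qquad Y\le Cd^{1/4}G^{3/4}\,,\qquad\|\delta u\|\le CG\,.
\end{equation}
By the Cauchy--Schwarz inequality, $\int f_j\cdot\delta\gamma\le v_j\big(\int\ell_{j-1}(\delta\gamma\cdot\nu_{j-1})^2\big)^{1/2}\le v_j(d^2+e)^{1/2}$, where
\[
e=C\big(Y_jZd+(Z_j+Y_j^2)Z^2\big)\,.
\]
As in~\eqref{convexity} we obtain
\begin{equation}\label{lower}
E(\tilde u)-E(u_j)+v_j(d^2+e)^{1/2}\ge\tfrac12Q-Cd^2\,.
\end{equation}
We let $u_{j+1}$ minimize $E(\tilde u)+d^2/(2\eta)$ among the networks close to $u_j$. A minimizer exists by the direct method, since closeness is a closed convex condition and~\eqref{multiplicative} bounds minimizing sequences. From now on $\tilde u=u_{j+1}$. We put $V_{j+1}=\eta^{-1}\delta\gamma\cdot\nu_j$, so that $v_{j+1}=d/\eta$.

Let $A^2=Q+d^2/\eta$. By~\eqref{multiplicative} and~\eqref{induction}, $Z\le C\eta^{3/8}A$ and $e\le C\eta^{5/4}A^2$. Minimality and~\eqref{lower} give
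\[
\tfrac12A^2\le v_j\sqrt\eta\,(1+C\eta^{1/4})A+C\eta A^2\,,
\]
so $A\le3B\sqrt\eta$ for small $\eta$. Hence $v_{j+1}\le3B$, $\|\delta u\|\le C\sqrt\eta$ and $Z+Y\le C\eta^{5/8}\le\sqrt\eta$. In particular the closeness constraint is not active, and $u_{j+1}\in\M_{3\L ambda}$ if we understand this as $u_{j+1}\in\M_{3\Lambda}$.

\step{Step 2: The network $u_{j+1}$ is balanced by $f_{j+1}=\ell_jV_{j+1}\nu_j$.}
We use the following multiplier rule. Let $\xi$ be a local minimizer of a $C^1$--function $J$ on $\mathcal C\cap\Phi^{-1}(0)$, where $\mathcal C$ is a closed convex subset of a Banach space and $\Phi$ is a $C^1$--map into $\R^n$. Then there are $\lambda_0\in\{0,1\}$ and $\lambda\in\R^n$, not both zero, with $(\lambda_0J'(\xi)+\lambda\cdot\Phi'(\xi))(\mathcal C-\xi)\ge0$. This is~\cite[Theorem~3.1]{ZK} if the cone generated by $\Phi'(\xi)(\mathcal C-\xi)$ is $\R^n$, and follows by separation otherwise.

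We take $\gamma^i(0),\ell^i,\theta^i,p_O,\varphi_O$ as independent variables, and $\mathcal C$ is the epigraph of $E$. The constraints are the conditions on positions and angles at the ends. In this step we drop the index $j+1$, and $\delta$ denotes the difference between arbitrary values $\ell_*,\theta_*,\dots$ of the variables, with finite energy $E_*$, and those of the minimizer. We obtain vectors $N^i_y$ and numbers $k^i_y$, with $k^i_y=0$ at Navier endpoints, such that
\[
\lambda_0\Big(E_*-E+\int f\cdot\psi\Big)+\sum_O\sum\nolimits_O\pm\Big(N^i_y\cdot(\psi^i(y)-\delta p_O)-2k^i_y(\delta\theta^i(y)-\delta\varphi_O)\Big)\ge0\,.
\]
Here $\psi=\delta\gamma(0)+\int_0^x(\delta\ell\,\tau+\ell\,\delta\theta\,\nu)$, and $\delta p_O=0$, $\delta\varphi_O=0$ at endpoints. Varying $p_O$ and $\varphi_O$ gives the junction conditions. Define $N$ and $\hat k$ on each edge by $N'=-\lambda_0f$ and $2\hat k'=\ell N\cdot\nu$, with values $N^i_0$ and $k^i_0$ at $x=0$. Varying $\gamma^i(0)$ and adding constants to $\theta^i$ shows that their values at $x=1$ are $N^i_1$ and $k^i_1$. After an integration by parts, the inequality says that on each edge $(\ell,k)$ minimizes
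\[
\int_0^1\ell_*\big(\lambda_0(k_*^2+\mu)-2\hat kk_*+N\cdot\tau\big)\dd x\qquad\text{over }\ell_*\ge0,\ k_*\in L^2(0,1)\,.
\]
If $\lambda_0=0$, then $\hat k\equiv0$ and $N$ is constant on each edge. On a non--collapsed edge $N\cdot\nu\equiv0$ and $\int_0^1N\cdot\tau\dd x=0$, so $N=0$. The junction conditions then give $N=0$ on the collapsed edges, and all multipliers vanish, which is impossible. Thus $\lambda_0=1$. The expression above is then $\ell_*\big(\int_0^1(k_*-\hat k)^2\dd x+\sigma\big)$, with $\sigma$ computed from $\hat k$ and $N$. Hence $\sigma\ge0$, $\ell\sigma=0$ and $\theta'=\ell\hat k$, as claimed.

\step{Step 3: Bounds that are uniform in $\eta$.}
The multipliers of $u_{j+1}$ are bounded. Lemma~\ref{identity} for the pair $(u_{j+1},u_j)$, together with~\eqref{multiplicative} and Young's inequality, gives
\[
E(u_j)-E(u_{j+1})-\eta v_{j+1}^2\ge-C(Z+Y)^2\ge-\tfrac14Q-Cd^2\,.
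\]
We add~\eqref{lower} and use $v_j(d^2+e)^{1/2}\le\frac\eta2(v_j^2+v_{j+1}^2)+\frac e{2\eta}$. This yields
\[
\eta^{-1}(v_{j+1}^2-v_j^2)+\tfrac14g_{j+1}^2\le C+\eta^{-3}e\,.
\]
By~\eqref{multiplicative} we have $Z_r\le C\eta g_r^{1/4}$ and $Y_r\le C\eta g_r^{3/4}$ for $r\in\{j,j+1\}$. Also $Y_j^2\le\eta$. Therefore $\eta^{-3}e\le C(1+g_j+g_{j+1})$. Young's inequality and summation give
\[
v_{j+1}^2+\frac\eta8\sum_{r\le j+1}g_r^2\le v_0^2+C(j+1)\eta\,.
\]
As $\|u_r-u_{r-1}\|\le C\eta g_r$, there is $T=T(\Lambda,B)$ such that $v_{j+1}\le B$ and $u_{j+1}\in\M_{2\Lambda}$ whenever $j\eta\le T$. This closes the induction.

\step{Step 4: The limit $\eta\to0$.}
The piecewise affine interpolations of the $u_j$ are bounded in $H^1((0,T);X)$, and those of the $\gamma_j$ in $H^1((0,T);L^2)$. Along a subsequence they converge weakly in these spaces to $u$ and $\gamma$, and $u_j\to u(t)$ uniformly whenever $j\eta\to t$. By Lemma~\ref{closed}, each $u(t)$ is admissible with slope at most $B$, the map $u$ is continuous into $\M$, and the loads converge weakly to $\ell V\nu$. By their definition they also converge weakly, in space and time, to $\ell(\dot\gamma\cdot\nu)\nu$. Hence $u$ is a solution.
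\end{proof}

\subsection{Comparison of solutions and a priori estimates}

For a solution $u$ we write $v(t)$ for the slope of $u(t)$, and
\[
a=\max_i\big(|\dot\ell^i|+\|\dot\gamma^i\|_\infty\big)\,,\qquad b=\max_i\|\dot\theta^i\|_\infty\,,\qquad\beta=1+v^2+a^{8/5}+b^{8/7}\,.
\]
These functions satisfy $a,b,v\in L^2_{\mathrm{loc}}(0,T)$ and $\beta\in L^1_{\mathrm{loc}}(0,T)$.

\begin{prop}\label{comparison}
Let $u$ and $\tilde u$ be solutions with values in $\M_\Lambda$ which are close on some time interval. Almost everywhere on this interval,
\begin{equation}\label{onesided}
\frac{\mathrm d}{\mathrm dt}d^2+\tfrac12Q\le C\big(\beta+\tilde v^2+\tilde a^{8/5}\big)d^2+C(1+\tilde v)^2\tilde d^2\,.
\end{equation}
Consequently $D^2=d^2+\tilde d^2$ satisfies
\begin{equation}\label{gronwall}
\frac{\mathrm d}{\mathrm dt}D^2+\tfrac12Q\le C(\beta+\tilde\beta)D^2\,.
\end{equation}
\end{prop}
\begin{proof}
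Let $w=\delta\gamma\cdot\nu$. We may take $V=\dot\gamma\cdot\nu$ and $\tilde V=\dot{\tilde\gamma}\cdot\tilde\nu$ on all edges. Then
\[
\frac12\frac{\mathrm d}{\mathrm dt}d^2=\int\ell w\big(\dot{\tilde\gamma}\cdot\nu-V\big)+\int\ell w\,\delta\gamma\cdot\dot\nu+\frac12\int\dot\ell w^2\,.
\]
The last two terms are bounded by $C(bZd+aZ^2)$. In the term $\int\ell w\,\dot{\tilde\gamma}\cdot\nu$ we replace successively $\dot{\tilde\gamma}\cdot\nu$ by $\tilde V$, then $\ell$ by $\tilde\ell$, and then $w$ by $\delta\gamma\cdot\tilde\nu$. The errors are at most $C\tilde aYd$, $C\tilde aZ^2$ and $C\tilde vZY$. Adding~\eqref{convexity} for the pairs $(u,\tilde u)$ and $(\tilde u,u)$ gives
\[
\int\big(\tilde\ell\tilde V\tilde\nu-\ell V\nu\big)\cdot\delta\gamma\le-\tfrac12Q+C(1+v)^2d^2+C(1+\tilde v)^2\tilde d^2\,.
\]
By Lemma~\ref{interpolation} and $d\le h^2G_h$, the sum of all error terms is at most
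\[
C\big((a+\tilde a)h^{5/2}+\tilde vh^2+bh^{7/2}\big)G_h^2\,.
\]
We choose $h=c(\beta+\tilde v^2+\tilde a^{8/5})^{-1/4}$ with $c$ small, which is allowed by Lemma~\ref{bounds}. The errors are then at most $\frac14Q+h^{-4}d^2$. This proves~\eqref{onesided}. Exchanging the two solutions and adding gives~\eqref{gronwall}.
\end{proof}

\begin{prop}\label{apriori}
Let $u$ be a solution on $[0,T)$ with values in $\M_\Lambda$, and let $\D(t)=\int_0^tv^2$. Then $u(t)$ is admissible for every $t>0$, and $E(u(t))=E(u(0))-\D(t)$. For $0<t_0<t<T$ with $t\le1$,
\begin{gather}
t\,v(t)^2+\int_0^tr\,\|\dot u(r)\|^2\dd r\le C\D(t)\,,\label{smoothing}\\
\int_0^ta\le Ct^{3/8}\D(t)^{1/2}\,,\qquad\int_0^tb\le Ct^{1/8}\D(t)^{1/2}\,,\qquad\int_{t_0}^t\beta\le C\big(1+|\log t_0|^{3/7}\big)\,.\label{modulus}
\end{gather}
\end{prop}
\begin{proof}
Call a time $t$ good if $u$ is differentiable at $t$ and satisfies the equation there. Almost every time is good. Fix good times $t_1<t_2$, and apply~\eqref{gronwall} on $[t_1,t_2]$ to $\tilde u=u(\cdot+\eta)$, with $\eta=1/j\to0$. At good times $D^2/\eta^2\to2v^2$, and $\tilde\beta\to\beta$ in $L^1(t_1,t_2)$. By Gronwall's lemma $D/\eta$ is bounded on $[t_1,t_2]$, so $v$ is essentially bounded there. With $q=\liminf Q/\eta^2$, Fatou's lemma and dominated convergence give
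\begin{equation}\label{second}
v(t_2)^2+\frac14\int_{t_1}^{t_2}q\le v(t_1)^2+C\int_{t_1}^{t_2}\beta v^2\,.
\end{equation}
By Lemma~\ref{closed}, $u(t)$ is admissible for every $t>0$, with locally bounded slope. Then~\eqref{convexity}, used in both directions, shows that $|E(u(t))-E(u(t'))|\le C'\|u(t)-u(t')\|$ for nearby positive times, with $C'$ locally bounded. So $E(u(t))$ is locally absolutely continuous. Using~\eqref{convexity} for increments of both signs shows that its derivative is $-v^2$ almost everywhere. This is the energy identity, and it implies $\D\le\Lambda$.

Put $g=\sqrt q+(1+v)v$. At a good time we divide the estimates of Lemma~\ref{interpolation} by $\eta$ and let $\eta\to0$. We get $\|\dot u\|\le Cg$, and $a+hb\le C(h^{-1/2}v+h^{3/2}\sqrt q)$ for all $h\le c(1+v)^{-1/2}$. The choice $h=c\sqrt{v/g}$, or $h\to0$ if $v=0$, gives
\begin{equation}\label{ab}
a\le Cv^{3/4}g^{1/4}\,,\qquad b\le Cv^{1/4}g^{3/4}\,,\qquad\beta\le C\big(1+v^{2/7}g^{6/7}\big)\,,
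\end{equation}
where the last inequality uses $v^2\le g$. By Young's inequality, $\beta v^2\le\varepsilon g^2+C_\varepsilon(1+v^2)v^2$ for every $\varepsilon>0$. Hence~\eqref{second} implies
\[
v(t_2)^2+c\int_{t_1}^{t_2}g^2\le v(t_1)^2+C\int_{t_1}^{t_2}(1+v^2)v^2\,.
\]
Since $\int v^2\le\Lambda$, Gronwall's lemma gives $v(t_2)^2+\int_{t_1}^{t_2}g^2\le Cv(t_1)^2$ for $t_2\le1$. Integrating over $t_1\in(0,t_2)$ we obtain
\[
t\,v(t)^2+\int_0^tr\,g(r)^2\dd r\le C\D(t)
\]
for good $t\le1$, and by Lemma~\ref{closed} for all $t\le1$. This proves~\eqref{smoothing}. The bounds~\eqref{modulus} follow from~\eqref{ab} by H\"older's inequality. For instance,
\[
\int_{t_0}^tv^{2/7}g^{6/7}\le\Big(\int_0^tv^2\Big)^{1/7}\Big(\int_0^trg^2\Big)^{3/7}\Big(\int_{t_0}^t\frac{\mathrm dr}r\Big)^{3/7}\,.\qedhere
\]
\end{proof}

\subsection{Existence, uniqueness and continuous dependence}

By a \emph{classical solution} we mean, as in~\cite{GMP1}, a family of regular networks with parametrisations of class $C^{\frac{4+\alpha}4,4+\alpha}$ which satisfy~\eqref{motion} and the natural boundary conditions.

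\begin{teo}\label{wellposed}
For every $u_0\in\M$ there is a unique maximal solution $u:[0,T)\to\M$ with $u(0)=u_0$. It has the following properties.
\begin{enumerate}
\item[(a)] For every $t\in(0,T)$ the network $u(t)$ is admissible, its multipliers depend continuously on $t$, and $E(u(t))+\int_0^tv^2=E(u_0)$.
\item[(b)] If $T<\infty$, then $\rho(u(t))\to0$ as $t\to T$.
\item[(c)] Let $u_{0,j}\to u_0$ in $\M$ and $t\in(0,T)$. For large $j$ the solution $u_j$ starting at $u_{0,j}$ exists at time $t$. Moreover $u_j(t)\to u(t)$ in $\M$, and the multipliers converge uniformly.
\item[(d)] A classical solution starting at $u_0$ is, on its whole interval of existence, a reparametrisation of $u$.
\end{enumerate}
\end{teo}
\begin{proof}
\step{Step 1: Uniqueness.}
Let $u$ and $\tilde u$ be solutions with the same initial network. On a short interval $[0,t_1]$ they take values in some $\M_\Lambda$ and are close. By~\eqref{modulus}, $D(t_0)\le CZ(t_0)\le Ct_0^{3/8}$. For $t_0<t\le t_1$, \eqref{gronwall} and~\eqref{modulus} give
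\[
D(t)^2\le Ct_0^{3/4}\exp\big(C|\log t_0|^{3/7}\big)\,.
\]
Letting $t_0\to0$ we find $d(t)=0$. Lemma~\ref{interpolation} with $h\to0$ gives $Z=Y=0$, that is $u(t)=\tilde u(t)$. The same argument applies at any time at which the solutions agree, so they agree on their common interval.

\step{Step 2: Existence.}
Let first $u_0\in\M_\Lambda$ be admissible. By~\eqref{modulus}, a solution cannot leave $\M_{2\Lambda}$ before a time $T_0=T_0(\Lambda)\le1$, and by~\eqref{smoothing} it satisfies $v(t)^2\le C/t$ until then. So we can apply Proposition~\ref{shorttime} repeatedly, and the solution exists on $[0,T_0]$.

Now let $u_{0,j}\in\M_\Lambda$ converge in $\M$ to $u_0$, and suppose that solutions $u_j$ starting at $u_{0,j}$ exist on $[0,T_0]$. By Proposition~\ref{apriori} they are bounded in $H^1((t_0,T_0);X)$ for each $t_0>0$, they are equicontinuous on $[0,T_0]$ for uniform convergence, and $v_j(t)^2\le C/t$. A subsequence converges uniformly to some $u$. As in Step~4 of Proposition~\ref{shorttime}, Lemma~\ref{closed} shows that $u$ is continuous into $\M$ and solves the equation for $t>0$. It also shows that $u_j(t)\to u(t)$ in $\M$, with uniform convergence of the multipliers.

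As $t\to0$ we have $u(t)\to u_0$ weakly in $X$, and $E(u(t))\le E(u_0)$. By lower semicontinuity the energy of each edge converges. If $\ell^i(0)>0$, this implies strong convergence of $\theta^i$ in $H^1$. If $\ell^i(0)=0$, the same follows from $\|(\theta^i)'\|_{L^2}^2\le\Lambda\ell^i$. So $u$ is a solution starting at $u_0$.

By Lemma~\ref{density}(a), every $u_0\in\M$ therefore has a solution, on an interval whose length depends only on an upper bound for $E(u_0)$ and a lower bound for $\rho(u_0)$. This gives the maximal solution and (b). Property (a) follows from Proposition~\ref{apriori} and Lemma~\ref{closed}. By uniqueness, the compactness argument above proves (c) for $t\le T_0$, and finitely many repetitions prove it for all $t<T$.

\step{Step 3: Classical solutions.}
Let $\tilde u$ be the constant speed reparametrisation of a classical solution. It is continuous into $\M$ and admissible with locally bounded slope. The time derivative of the arclength of a piece of a curve is the difference of the tangential velocities at its ends minus $\int kV\dd s$. Hence $\tilde\ell$ and $\tilde\gamma$ are continuously differentiable in time, and $\tilde a$ is locally bounded. The proof of~\eqref{onesided} uses nothing more about $\tilde u$. Since $u_0$ is admissible, Proposition~\ref{shorttime} and uniqueness show that near $t=0$ the slope $v$ is bounded and $\beta$ is integrable. By Lemma~\ref{interpolation}, $\tilde d^2\le CZ^2\le\varepsilon Q+C_\varepsilon d^2$. So~\eqref{onesided} and Gronwall's lemma give $d=0$ for small times, and we conclude as in Step~1. By (b), $u$ exists at least as long as $\tilde u$.
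\end{proof}

The \emph{total curvature} of an oriented cycle is the sum of $\pm(\theta^i(1)-\theta^i(0))$ over its edges. It depends only on the numbers $\alpha^i_y$.

\begin{cor}\label{cycles}
If $T<\infty$, then the length of the shortest cycle tends to zero as $t\to T$. The length of a cycle is bounded below by a positive constant depending only on $E(u_0)$ and the fixed data in each of the following cases:
\begin{itemize}
\item its total curvature is not zero;
\item it has at most five edges, and its vertices are triple junctions with angles of $120$ degrees.
\end{itemize}
If every cycle is of one of these kinds, then $T=\infty$ and $\inf_t\rho(u(t))>0$. This includes all trees, and all Theta--networks with angles of $120$ degrees.
\end{cor}
\begin{proof}
A path between two endpoints is at least as long as their distance, so the first claim follows from Theorem~\ref{wellposed}(b). Along the edges of a cycle of length $L>0$, the tangent turns in total by at most $\sqrt{LE(u_0)}$ in absolute value. This settles the first case.

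In the second case the tangent jumps by $\pm\pi/3$ at each vertex. If $L$ is small, the jumps must add up to a multiple of $2\pi$. As there are at most five of them, their sum is zero, and at most two have the same sign. All tangents then lie in a sector of opening less than $\pi$. This is impossible for a closed curve of positive length.
\end{proof}

\section{Long time behaviour and singularities}

\subsection{Convergence}

\begin{teo}\label{convergence}
Let $u$ be a solution on $[0,\infty)$ with $\inf_t\rho(u(t))>0$. Then $u(t)$ converges in $\M$ to a stationary network $u_\infty$, and the multipliers converge uniformly. If $\sigma^i>0$ for $u_\infty$, then $\ell^i(t)=0$ for all large $t$.
\end{teo}
\begin{proof}
We use the \L ojasiewicz--Simon inequality in the following form~\cite[Theorem~1]{FM}. Let $\mathcal L$ be a real analytic function on a Hilbert space, and let $\xi_\infty$ be a critical point at which the Hessian is a Fredholm operator. Then there are $\vartheta\in(0,1/2]$ and $C$ such that $|\mathcal L(\xi)-\mathcal L(\xi_\infty)|^{1-\vartheta}\le C\|\mathcal L'(\xi)\|$ near $\xi_\infty$.

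Consider the affine Hilbert space of all $\xi=(p,\lambda,\theta,k,\bar N)$ in which the endpoints are at their positions, $\theta\in H^1(0,1)^m$ satisfies the angle conditions, $\lambda\in\R^m$, $k\in L^2(0,1)^m$ and $\bar N\in(\R^2)^m$. On it we define the analytic function
\[
\mathcal L(\xi)=\int\Big(2k\theta'+\lambda^2\big(\mu-k^2+\bar N\cdot\tau(\theta)\big)\Big)-\sum_i\bar N^i\cdot\big(p_{O(i,1)}-p_{O(i,0)}\big)\,.
\]
Its Hessian is the form $\int(4\,\delta k\,\delta\theta'-2\lambda^2\delta k^2)$ plus a compact form. The former is given by an invertible matrix in the variables $(\delta\theta',\delta k)$, so the Hessian is Fredholm.

To an admissible $u\in\M_\Lambda$ we associate $\xi(u)=(p,\sqrt\ell,\theta,k,N(0))$. Then $\mathcal L(\xi(u))=E(u)$, and the derivatives in $k$ and $\bar N$ vanish. Since $\|N-N(0)\|_\infty\le Cv$, the system~\eqref{system} shows that the derivatives in $\theta$ and $p$ are $O(v)$. The derivative in $\lambda^i$ is $2\sqrt{\ell^i}\,\sigma^i+O(v)=O(v)$. Thus $\|\mathcal L'(\xi(u))\|\le Cv$.

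Let $\mathcal E(t)=E(u(t))-\lim_{r\to\infty}E(u(r))$. Applying~\eqref{smoothing} from the initial time $t$ gives
\begin{equation}\label{late}
v(t+1)^2+\int_{t+1/2}^{t+1}\|\dot u\|^2\le C\big(\mathcal E(t)-\mathcal E(t+1)\big)\,,
\end{equation}
and in particular $v(t)\to0$. We claim that there is an integer $j\ge3$ with $\mathcal E(t)^{1-1/j}\le jv(t)$ for all $t\ge j$. Otherwise choose times $t_j\ge j$ at which this fails. We may translate $u(t_j)$ if there is no endpoint, and add a common multiple of $2\pi$ to all angle functions if there is no clamped endpoint. This changes neither energy nor slope, and makes the sequence bounded. By Lemma~\ref{closed}, a subsequence converges with its multipliers to a stationary network, which gives a critical point of $\mathcal L$. The \L ojasiewicz--Simon inequality at this point contradicts the choice of $t_j$.

Since $\dot{\mathcal E}=-v^2$, the claim implies $\mathcal E(t)\le C't^{-1-2\varepsilon}$ for some $C',\varepsilon>0$. Summing~\eqref{late} gives $\int_t^\infty\|\dot u\|^2\le C\mathcal E(t-1)$, so $\int_t^{2t}\|\dot u\|\le C''t^{-\varepsilon}$ for large $t$. Hence $u(t)$ converges in $X$. Lemma~\ref{closed} shows that the limit is stationary, and that energy and multipliers converge. The last statement follows from $\ell^i\sigma^i=0$.
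\end{proof}

\subsection{Collapse and reopening}

Fix an edge $i_0$, and let $\mathcal S$ be the set of networks in $\M$ in which exactly this edge is collapsed. For Triods these are the networks whose junction sits at the endpoint of the edge $i_0$. For Theta--networks they consist of two loops with a common quadruple point.

\begin{teo}\label{reopening}
Let $U\subset\M$ be an open set which meets $\mathcal S$, and let $n\in\mathbb N$ and $\varepsilon>0$. There are times $0<t_1<t_1'<\dots<t_n<t_n'<\varepsilon$ and a nonempty open set $U'\subset U$ of regular networks such that every solution starting in $U'$ satisfies, for $j=1,\dots,n$,
\[
\ell^{i_0}(t)=0\ \text{ for all $t$ near }t_j\,,\qquad\ell^{i_0}(t_j')>0\,.
\]
\end{teo}
\begin{proof}
For $t>0$ let $U_t^-$ and $U_t^+$ be the sets of initial networks whose solution exists at time $t$ and satisfies $\sigma^{i_0}(t)>0$ and $\ell^{i_0}(t)>0$, respectively. They are open by Theorem~\ref{wellposed}(c). We show that for each sign there is $t\in(0,\varepsilon)$ such that $U\cap U_t^\pm$ meets $\mathcal S$.

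By Lemma~\ref{density}(b), $U\cap\mathcal S$ contains an admissible network with $\sigma^{i_0}=1$. Its solution has bounded slope near $t=0$ by Proposition~\ref{shorttime}. So $\sigma^{i_0}(t)\to1$ as $t\to0$ by Lemma~\ref{closed}, and the network lies in $U_t^-$ for small $t$.

Next take $u_0\in U\cap\mathcal S$ as in Lemma~\ref{density}(b) with $\sigma^{i_0}=-1$. Suppose that its solution has $\ell^{i_0}(t)=0$ for all small $t$. Then the term with $\sigma^{i_0}$ in Lemma~\ref{identity} vanishes for the pair $(u_0,u(t))$. As in~\eqref{convexity} we get
\[
\D(t)=E(u_0)-E(u(t))\le Cd\,,
\]
where $d$ refers to this pair and constants now depend on $u_0$. For small $t$ the lengths of the other edges are comparable to their initial values. Since $|\dot\gamma\cdot\nu(0)|\le|\dot\gamma\cdot\nu|+a\|\theta-\theta(0)\|_\infty$, \eqref{modulus} gives
\[
d\le C\int_0^tv+C\int_0^ta\int_0^tb\le C\sqrt{t\,\D(t)}\,.
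\]
Hence $\D(t)\le Ct$, and $v$ is bounded near $t=0$ by~\eqref{smoothing}. By Lemma~\ref{closed}, $u_0$ is admissible. This contradicts $\sigma^{i_0}=-1$ by Remark~\ref{unique}. Thus $u_0\in U_t^+$ for some $t<\varepsilon$.

We apply this $2n$ times, with alternating signs and starting with $+$. Each time we replace $U$ by $U\cap U_t^\pm$ and $\varepsilon$ by $t$. We end with a nonempty open set, and $U'$ is the set of its regular elements, which is open and nonempty by Lemma~\ref{density}(a). Finally $\sigma^{i_0}$ is continuous in time, so $\sigma^{i_0}(t_j)>0$ forces $\ell^{i_0}=0$ near $t_j$.
\end{proof}

By Lemma~\ref{density}(a), the set $U'$ contains smooth networks which satisfy all compatibility conditions of~\cite{GMP1}. By Theorem~\ref{wellposed}(d), their classical $C^1$--flow ceases to exist before the time $t_1$.

\subsection{Degenerate limits}

By scaling we may assume that $\mu=1$. For $n\in\mathbb N$ consider Theta--networks whose three edges run from a junction $O^1$ to a junction $O^2$, with
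\[
\alpha^1_0=-\alpha^2_0=\tfrac{2\pi}3\,,\qquad\alpha^2_1=-\alpha^1_1=\tfrac{2\pi}3+2\pi n\,,\qquad\alpha^3_0=\alpha^3_1=0\,.
\]
All angles are $120$ degrees, and the first two curves make $n$ additional turns in opposite directions. Put $\omega_n=\frac{4\pi}3+2\pi n$.

\begin{teo}\label{permanent}
There is $\varepsilon>0$ such that for all large $n$ the open set $\{u\in\M:E(u)<4\omega_n+\varepsilon\}$ contains regular networks, and every solution starting in it has $\ell^3(t)=0$ for all large $t$. In particular it converges to a degenerate stationary Theta--network.
\end{teo}
\begin{proof}
The total curvatures of the second and first curve differ by $2\omega_n$. Therefore
\begin{equation}\label{excess}
E(u)-4\omega_n=\int_{\gamma^1}(k+1)^2\dd s+\int_{\gamma^2}(k-1)^2\dd s+\int_{\gamma^3}(k^2+1)\dd s\,.
\end{equation}
Let $\gamma^2$ be the curve whose tangent angle $\theta$ increases from $\alpha^2_0$ to $\alpha^2_1$ and whose radius of curvature is $1+e\cdot\tau(\theta)$, where $e\in\R^2$. Over this range of angles, $\int\tau\dd\theta=O(1)$ and $\int\tau\otimes\tau\dd\theta=\pi n\,\mathrm{Id}+O(1)$. So the curve is closed for some $e=O(1/n)$. Let $\gamma^1$ be its mirror image, and let $\ell^3=0$. For this network~\eqref{excess} is $O(1/n)$. By Lemma~\ref{density}(a), the set in the statement contains regular networks for large $n$.

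By Corollary~\ref{cycles} and Theorem~\ref{convergence}, a solution starting in this set converges to a stationary network for which~\eqref{excess} is less than $\varepsilon$. It suffices to show that this network has $\sigma^3>0$. Its third curve turns by at most $\varepsilon$, so the second turns by at least $\omega_n-\varepsilon$. Since $\int_{\gamma^2}(k-1)^2\dd s<\varepsilon$, we have $\ell^2\ge\pi$ for small $\varepsilon$, and $\theta^2$ differs from $\theta^2(0)+s$ by $O(\sqrt\varepsilon)$ for $0\le s\le\pi$. The force $N^2$ is constant and satisfies $N^2\cdot\tau=k^2-1$ along this curve. Hence
\[
|N^2|\le\int_0^\pi|N^2\cdot\tau|\dd s=\int_0^\pi|k^2-1|\dd s\le C\sqrt\varepsilon\,,
\]
with an absolute constant $C$. It follows that $|k^2-1|\le C\sqrt\varepsilon$ on the whole curve. By continuity and~\eqref{excess}, its curvature is $1+O(\sqrt\varepsilon)$. In the same way $N^1=O(\sqrt\varepsilon)$, and the curvature of $\gamma^1$ is $-1+O(\sqrt\varepsilon)$. The conditions at $O^1$ now show that the force and the moment of the third edge are $O(\sqrt\varepsilon)$ there. Thus $\sigma^3=1+O(\sqrt\varepsilon)>0$.
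\end{proof}

\end{document}
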